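\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{case}{Case}

\newcommand{\D}{\mathcal{D}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ht}{\mathcal{H}}
\newcommand{\Sl}{\mathcal{P}}
\newcommand{\Tor}{\mathcal{T}}
\newcommand{\Fr}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\REnd}{\operatorname{REnd}}
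\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\image}{\operatorname{im}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Stability conditions as transverse pairs]{Stability conditions on quivers with potential as transverse pairs of tropical points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
To each Bridgeland stability condition on the 3-Calabi--Yau category of a Jacobi-finite quiver with potential we attach two points of the tropical cluster variety. They play the roles of the horizontal and vertical foliations of a quadratic differential. Suppose that the $g$-vector fan is dense, as it is for marked surfaces and for tame Jacobian algebras. We prove that the whole stability manifold is then a covering space of an explicit open set of \emph{transverse pairs}, and that the fibres are the orbits of the autoequivalences acting trivially on the cluster category. This is a categorical form of the Gardiner--Masur theorem. It is close to sharp, since it fails for every Jacobi-finite non-degenerate potential on a mutation-infinite quiver.

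The covering need not be connected. For Labardini-Fragoso's potential on the once-punctured torus, the stability manifold has infinitely many connected components.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Labardini-Fragoso proved in \cite{L4} that flips of tagged triangulations induce mutations of the associated quivers with potential (QPs). By Keller--Yang \cite{KY}, a marked surface therefore determines a 3-Calabi--Yau category $\D$. Bridgeland and Smith \cite{BS} built on this to identify one connected component $\Stab_\triangle(\D)$ of the space $\Stab(\D)$ of stability conditions, modulo autoequivalences, with a space of quadratic differentials. Their theorem leaves out the other components, if there are any, as well as once-punctured closed surfaces and spheres with few punctures. It does not apply to QPs without a surface model.

The aim of this paper is a description of $\Stab(\D)$ that uses no surface and covers all components at once. Our guide is the theorem of Gardiner and Masur \cite{GM}: a holomorphic quadratic differential is determined by its horizontal and vertical measured foliations, and the pairs of foliations that occur are those which are jointly transverse. The cluster-theoretic counterpart of the space of measured foliations is the real tropical cluster variety $\X$ of Fock and Goncharov \cite{FG}. Each cluster-tilting object $T$ of the cluster category identifies $\X$ with the space of linear forms on dimension vectors of $\End(T)$-modules. We construct a continuous map
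\[
\pi=(h,v):\Stab(\D)\longrightarrow\X\times\X .
\]
It is invariant under the group $G$ of autoequivalences that act trivially on the cluster category. We call a pair $(h,v)$ \emph{transverse} if there are a cluster-tilting object $T$ and a constant $c>0$ such that every finite-dimensional $\End(T)$-module $M$ satisfies
\begin{equation}\label{eq:transverse}
\max_{M\twoheadrightarrow M''}h(M'')\;+\;\max_{M'\subseteq M}\big(-v(M')\big)\;\geq\;c\dim M .
\end{equation}

Our main result is Theorem \ref{thm:GM}. It says that if the $g$-vector fan is dense, then $\pi$ is a covering map onto the set of transverse pairs and induces a homeomorphism
\[
\Stab(\D)/G\;\cong\;\{\text{transverse pairs in }\X\times\X\}.
\]
The hypothesis holds for every Jacobi-finite non-degenerate potential on the quiver of a marked surface, including the surfaces left out in \cite{BS}. It also holds for every tame Jacobian algebra, with loops and 2-cycles allowed.

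We now go through the sections. Section \ref{sec:background} fixes notation. In Section \ref{sec:frames} we truncate a cluster-tilting object with respect to a bounded t-structure, and obtain a basis of $K_0(\D)$ adapted to that t-structure. These bases are used in Section \ref{sec:tropical} to define $\X$ and $\pi$. In Section \ref{sec:charts} we show, for an arbitrary Jacobi-finite QP, that the pairs satisfying \eqref{eq:transverse} for a fixed $T$ parametrize an open subset of $\Stab(\D)$. Section \ref{sec:GM} contains the main theorem.

The last two sections mark its limits. In Section \ref{sec:wild} we prove that a triple arrow anywhere in the mutation class prevents $\pi$ from separating $G$-orbits. For Jacobi-finite non-degenerate QPs this settles when the Gardiner--Masur theorem holds, apart from the mutation classes $X_6$ and $X_7$ (Corollary \ref{coro:dichotomy}). In Section \ref{sec:torus} we prove that $\Stab(\D)$ has infinitely many components for the once-punctured torus with the potential of \cite{L4}. So the stability manifold of a triangulated surface need not be connected, and the component studied in \cite{BS} need not be the only one. We do not decide connectedness for the other punctured surfaces.

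The closest earlier work is the following. Besides \cite{BS}, the distinguished component was studied for unpunctured surfaces by King and Qiu \cite{KQ}. Keating, Smith and Wemyss \cite{KSW} point out that connectedness is not known for the categories of surfaces. August and Wemyss \cite{AW} determined the stability manifolds of contraction algebras, where the $g$-vector fan is a hyperplane arrangement. Otani and Wu \cite{OW} proved connectedness for derived categories of acyclic quivers. Analytic versions of the Gardiner--Masur theorem for meromorphic differentials can be found in \cite{GW,DGT}, and we do not use them. The passage from a linear form on dimension vectors to a tilted heart is taken from Bridgeland \cite{B2}. Our truncation of cluster-tilting objects is modelled on the fundamental domains of Amiot \cite{A} and Iyama--Yang \cite{IY}. The idea of separating components by playing a symmetry against a spherical twist is due to Ouchi and Yoshida \cite{OY}, who apply it to projective varieties.

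\section{Algebraic and categorical background}\label{sec:background}

\subsection{Ginzburg algebras and cluster categories}

We work over $\C$. Let $(Q,W)$ be a reduced QP with $n$ vertices whose Jacobian algebra $J$ is finite-dimensional. Let $\Gamma$ be its complete Ginzburg dg algebra and $D(\Gamma)$ the derived category. We write $Y^{\leq m}$ and $Y^{\geq m}$ for the standard truncations. Let $\D\subseteq D(\Gamma)$ consist of the objects with finite-dimensional total cohomology. By \cite{A,KY}, the category $\per\Gamma$ is Hom-finite and contains $\D$, and
\begin{equation}\label{eq:CY}
\Hom(P,X)^*\cong\Hom(X,P[3])\qquad\text{for }P\in\per\Gamma,\ X\in\D .
\end{equation}

Let $L:D(\Gamma)\to D(\Gamma)$ be the localization functor whose kernel is the localizing subcategory generated by $\D$. Its image consists of the objects $Y$ with $\Hom(X,Y)=0$ for all $X\in\D$. By \cite{N}, the essential image $\Cl$ of $\per\Gamma$ under $L$ is Amiot's \emph{cluster category} $\per\Gamma/\D$, which is Hom-finite and 2-Calabi--Yau.

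A \emph{seed} is a basic cluster-tilting object $T=T_1\oplus\dots\oplus T_n$ of $\Cl$. We put
\[
J_T=\End(T),\qquad V_T=\Hom(K_0(\md J_T),\R).
\]
For $\theta\in V_T$, we let $\theta_i$ be its value on the $i$-th simple module. We use the following facts.
\begin{enumerate}
\item[(F1)] A basic silting object $P\in\per\Gamma$ defines a t-structure on $D(\Gamma)$, with cohomology functors $H^j_P=\Hom(P,-[j])$. It restricts to a bounded t-structure on $\D$, with heart $\Ht_P\simeq\md\End(P)$.
\item[(F2)] The object $T=LP$ is a seed, and $L:\Hom(P,P[j])\to\Hom(T,T[j])$ is bijective for $j\leq0$. Every seed arises in this way. See \cite{A} and \cite[Section 5]{IY}.
\item[(F3)] The functor $\Hom(T,-):\Cl\to\md J_T$ is full and dense. It sends $T_i$ and $T_i[2]$ to the projective cover and the injective envelope of the $i$-th simple module \cite{KR}.
\end{enumerate}

In the situation of (F2) we call $P$ a \emph{lift} of $T$. A lift identifies $\Ht_P$ with $\md J_T$, and hence $K_0(\D)$ with $K_0(\md J_T)$. The latter identification depends only on the bijection between the indecomposable summands of $P$ and those of $T$. For $N\in\Cl$ we have $H_P^j(N)=\Hom(T,N[j])$.

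Let $G$ be the group of triangle autoequivalences of $D(\Gamma)$ whose restriction to $\Cl$ is isomorphic to the identity. Every autoequivalence of $D(\Gamma)$ preserves $\per\Gamma$ and $\D$, so $G$ acts on $\D$.

\subsection{Hearts and tilts}

By a \emph{heart} we mean the heart $\A$ of a bounded t-structure $(\A^{\leq0},\A^{\geq0})$ on $\D$. We say that $\A$ is a \emph{tilt} of a heart $\Ht$ if the objects of $\A$ have $\Ht$-cohomology only in degrees $0$ and $1$. Equivalently, the objects of $\Ht$ have $\A$-cohomology only in degrees $-1$ and $0$. In that case
\[
\Tor=\Ht\cap\A[1],\qquad\Fr=\Ht\cap\A
\]
is a torsion pair in $\Ht$, and it determines $\A$ \cite{HRS}. Write $tM$ and $fM$ for the torsion and torsion-free parts of $M\in\Ht$. There are natural short exact sequences in $\A$
\begin{equation}\label{eq:tilt}
0\to f\big(H^0_\Ht Y\big)\to H^0_\A Y\to t\big(H^1_\Ht Y\big)[-1]\to0 .
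\end{equation}

The category $\D$ is generated by finitely many simple modules. So every heart $\A$ is at finite distance from the standard one: there is an integer $d$ such that
\[
\D^{\leq-d}\subseteq\A^{\leq0}\subseteq\D^{\leq d},\qquad \D^{\geq d}\subseteq\A^{\geq0}\subseteq\D^{\geq-d}.
\]
This lets us extend the t-structure to the category $\widehat\D\subseteq D(\Gamma)$ of objects with finite-dimensional cohomology in each degree, which contains both $\per\Gamma$ and $\Cl$. We declare $Y\in\A^{\leq0}$ if $Y$ is bounded above and $Y^{\geq-m}\in\A^{\leq0}$ for all large $m$, and we define $\A^{\geq1}$ dually.

To see that this is a t-structure, note first that for $Y$ bounded above and $Y'$ bounded below we have $\Hom(Y,Y')=\Hom(Y^{\geq-m},Y'^{\leq m})$ for large $m$. This gives the orthogonality. To truncate an object $Y$, truncate $Y^{[-m,m]}\in\D$ for large $m$, and reattach $Y^{<-m}$ and $Y^{>m}$ with the octahedral axiom. The heart is still $\A$, and \eqref{eq:tilt} holds for $Y\in\widehat\D$.

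\subsection{Stability conditions}

Let $\Stab(\D)$ be the space of stability conditions $\sigma=(Z,\Sl)$ on $\D$ \cite{B1} with the support property: for some $c>0$ and all semistable $E$ we have $|Z(E)|\geq c\|E\|$, where $\|\cdot\|$ is a norm on $K_0(\D)\otimes\R$. The map $\sigma\mapsto Z$ is a local homeomorphism. We will need the following uniform version.

\begin{thm}[{\cite[Theorem 7.1]{B1}}]\label{thm:deformation}
Given $c>0$ and $\varepsilon>0$, there is an $\eta>0$ with the following property. If $\sigma$ satisfies the support property with constant $c$, and $\|Z'-Z\|<\eta$, then $Z'$ is the central charge of a stability condition whose slicing is at distance less than $\varepsilon$ from that of $\sigma$.
\end{thm}

The \emph{heart of $\sigma$} is $\Sl(0,1]$. For $\phi\in\R$, the \emph{rotation} $\sigma^\phi$ has central charge $e^{-i\pi\phi}Z$ and heart $\Sl(\phi,\phi+1]$. We abbreviate Harder--Narasimhan to HN.

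\section{The frame of a heart}\label{sec:frames}

\begin{lemma}\label{lemma:Morita}
Let $P_0$ be a lift of a seed $T$, and let $P$ be a perfect object with $LP\cong T$. Suppose that $\Hom(P,P[j])=0$ for $j>0$, and that $L$ is bijective on $\Hom(P,P[j])$ for $j\leq0$. Then $P$ is a lift of $T$, and some $\Phi\in G$ takes $P_0$ to $P$, summand by summand.
\end{lemma}

\begin{proof}
Let $E$ be the dg algebra obtained by truncating $\REnd(T)$ to non-positive degrees. The functor $L$ induces quasi-isomorphisms of both $\REnd(P_0)$ and $\REnd(P)$ with $E$. So $P_0$ and $P$ are represented by dg $E$-$\Gamma$-bimodules whose localization is $T$. By \cite{K}, the derived tensor functors $F_0,F:D(E)\to D(\Gamma)$ are fully faithful, and $F_0$ is an equivalence. Moreover, $LF\cong LF_0$. Put $\Phi=FF_0^{-1}$, so that $\Phi P_0\cong P$ and $L\Phi\cong L$.

Since $\D$ is the kernel of $L$ on $\per\Gamma$, the functor $\Phi$ maps $\D$ into $\D$. So does its right adjoint $F_0\RHom(P,-)$, because $P$ is perfect. Hence $\D$ has a semiorthogonal decomposition into $\Phi\D$ and its right orthogonal $\D''$. By \eqref{eq:CY} this decomposition is a direct sum.

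The groups $K_0(\Phi\D)$ and $K_0(\D)$ have the same rank, so $\D''$ contains no simple module. Each simple module is indecomposable, and therefore lies in $\Phi\D$. Thus $\Phi\D=\D$.

The thick subcategory generated by $P$ now contains $\D$, and its image in $\Cl$ contains the generator $T$. So it is all of $\per\Gamma$. This shows that $P$ is silting and that $\Phi$ is an equivalence. Finally, for $N\in\Cl$ we have natural isomorphisms $\Phi N\cong L\Phi N\cong LN\cong N$.
\end{proof}

\begin{prop}\label{prop:frame}
Let $\A$ be a heart and $T$ a seed. Up to isomorphism, there is a unique lift $P$ of $T$ such that $\A$ is a tilt of $\Ht_P$. It is given by the truncation triangle
\begin{equation}\label{eq:cut}
P\to T\to I\to P[1],\qquad P\in\A^{\leq0},\quad I\in\A^{\geq1}.
\end{equation}
\end{prop}

\begin{proof}
Define $P$ and $I$ by \eqref{eq:cut}, and choose any lift $P_0$ of $T$. For large $m$, the truncations $P^{\leq-m}$, $T^{\leq-m}$ and $P_0^{\leq-m}$ are isomorphic. Also $P^{>-m}$ and $P_0^{>-m}$ lie in $\D$. Hence $P$ is perfect. The object $I$ is bounded below and has finite-dimensional cohomology in each degree, so $LI=0$ and $LP\cong T$.

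For $X\in\D$, the duality \eqref{eq:CY} and the vanishing of $\Hom(X,T[j])$ give
\[
\Hom(P,X)^*\cong\Hom(X,P[3])\cong\Hom(X,I[2]).
\]
As $I[2]\in\A^{\geq-1}$, this space is zero when $X\in\A^{\leq-2}$. Consequently,
\begin{equation}\label{eq:two-term}
\Hom(P,X[j])=0\qquad\text{for }X\in\A\text{ and }j\notin\{0,1\}.
\end{equation}
For $j\geq2$ we have $P[j]\in\A^{\leq-2}$. Since $P$ is perfect, it follows that
\[
\Hom(P,P[j])=\Hom\big(P,(P[j])^{\geq-m}\big)=0\qquad\text{for large }m.
\]

Next, $\Hom(P,I[j])=0$ for $j\leq0$. So the map
\[
\Hom(P,P[j])\to\Hom(P,T[j])=\Hom(T,T[j])
\]
is bijective for $j\leq0$ and injective for $j=1$. For $j=1$ its target is zero. By Lemma \ref{lemma:Morita}, $P$ is a lift of $T$. By \eqref{eq:two-term}, $\A$ is a tilt of $\Ht_P$.

Conversely, let $P$ be a lift such that $\A$ is a tilt of $\Ht_P$. Then $P\in\A^{\leq0}$. By (F2), the cone of $P\to T$ has $\Ht_P$-cohomology only in degrees at least $2$, so it lies in $\A^{\geq1}$. Thus $P$ is the truncation of $T$.
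\end{proof}

\begin{defi}
If $\A$ is the heart of $\sigma=(Z,\Sl)$, we call the lift of Proposition \ref{prop:frame} the \emph{$T$-frame} of $\sigma$. Using this lift, we regard $Z$ as a homomorphism
\[
Z_T(\sigma):K_0(\md J_T)\to\C .
\]
\end{defi}

\begin{lemma}\label{lemma:orbits}
Two stability conditions $\sigma,\sigma'$ lie in the same $G$-orbit if and only if $Z_T(\sigma)=Z_T(\sigma')$. If their $T$-frames also coincide, then $\sigma=\sigma'$.
\end{lemma}

\begin{proof}
An element $\Phi\in G$ takes the $T$-frame of $\sigma$ to that of $\Phi\sigma$, summand by summand. So $Z_T$ is $G$-invariant.

For the converse, Lemma \ref{lemma:Morita} lets us assume that the frames coincide. Then the central charges coincide, and both hearts are tilts of the same $\Ht_P$. Let $\mathbb H$ be the upper half-plane together with $\R_{<0}$. For either torsion pair, the non-zero quotients of a torsion object have central charge in $-\mathbb H$, and the non-zero subobjects of a torsion-free object have central charge in $\mathbb H$. So there are no non-zero maps from either torsion class to either torsion-free class. Hence the torsion pairs are equal, and $\sigma=\sigma'$.
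\end{proof}

\begin{lemma}\label{lemma:constant}
Let $P$ be the $T$-frame of $\sigma$. There is a $\delta>0$ such that, for $0<\phi<\delta$, all stability conditions in some neighbourhood of $\sigma^\phi$ have $T$-frame $P$.
\end{lemma}

\begin{proof}
The object $P$ in \eqref{eq:cut} is an extension of $P^{\geq-m}$, which has finitely many HN factors, by $P^{<-m}$. For large $m$, the phases of the latter exceed $1$. So all phases of $P$ exceed some $\delta>0$, while all phases of $I$ are at most $0$. Suppose that the slicing $\Sl'$ is at distance less than $\min(\phi,\delta-\phi)$ from $\Sl$. Then \eqref{eq:cut} is also the truncation triangle of $T$ for the heart $\Sl'(\phi,\phi+1]$.
\end{proof}

\section{Tropical points: Definition and mutation rule}\label{sec:tropical}

Frames jump as $\sigma$ varies, so $Z_T(\sigma)$ is not a continuous function of $\sigma$. We show here that its imaginary part is continuous, and that it is independent of $T$ up to a change of coordinates.

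For $\sigma\in\Stab(\D)$ with heart $\A$, and a morphism $u$ of $\Cl$, define
\[
r_\sigma(u)=\Im Z\big(\image H^0_\A(u)\big).
\]
The function $r_\sigma$ depends only on the $G$-orbit of $\sigma$.

\begin{lemma}\label{lemma:continuous}
For each $u$, the number $r_\sigma(u)$ depends continuously on $\sigma$.
\end{lemma}

\begin{proof}
For $X\in\D$, put $\rho_j(X)=\Im Z(H^j_\A X)$. This is a sum $\sum_E w_j(\phi(E))|Z(E)|$ over the HN factors $E$ of $X$, where $w_j$ is a continuous function on $\R$. If $\sigma'$ is close to $\sigma$, the $\sigma'$-HN filtration of $X$ refines the $\sigma$-HN filtration. The $\sigma'$-factors of a given $E$ have phases close to $\phi(E)$, and their central charges add up to $Z'(E)$. So $\rho_j(X)$ is continuous in $\sigma$.

Near a given $\sigma$, we can replace $u$ by a truncation $u^{[-m,m]}:X\to Y$ in $\D$ without changing $H^0_\A(u)$. If $C$ is the cone of this morphism, the long exact cohomology sequence gives
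\[
r_\sigma(u)=\sum_{j\geq0}(-1)^j\big(\rho_j(Y)-\rho_j(C)+\rho_{j+1}(X)\big).
\]
The sum is finite, locally uniformly in $\sigma$.
\end{proof}

\begin{defi}
Let $\X=\{r_\sigma\mid\sigma\in\Stab(\D)\}$, with the topology of pointwise convergence. The \emph{horizontal} and \emph{vertical points} of $\sigma$ are
\[
h(\sigma)=r_\sigma,\qquad v(\sigma)=r_{\sigma^{-1/2}} .
\]
They define a continuous $G$-invariant map $\pi=(h,v):\Stab(\D)\to\X\times\X$.
\end{defi}

\begin{prop}\label{prop:coordinates}
For every seed $T$, the rule $r_\sigma\mapsto\Im Z_T(\sigma)$ is a well-defined homeomorphism $\X\to V_T$.
\end{prop}

\begin{proof}
Let $S_i$ be the $i$-th simple $J_T$-module. By (F3), there are an object $N_i\in\Cl$ with $\Hom(T,N_i)=S_i$ and morphisms
\[
a_i:T_i\to N_i,\qquad b_i:N_i[-1]\to T_i[1],
\]
such that $\Hom(T,a_i)$ is a projective cover and $\Hom(T,b_i[1])$ is an injective envelope.

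Let $P$ be the $T$-frame of $\sigma$, and put $\theta=\Im Z_T(\sigma)$. We apply \eqref{eq:tilt}, using $H^1_P(T_i)=0$. The map $H^0_\A(a_i)$ is the composite
\[
f(H^0_PT_i)\to fS_i\to H^0_\A N_i .
\]
Its first arrow is a surjection with torsion-free kernel, hence an epimorphism in $\A$. Its second arrow is a monomorphism in $\A$. So the image of $H^0_\A(a_i)$ is $fS_i$. Dually, the image of $H^0_\A(b_i)$ is $(tS_i)[-1]$. As $S_i$ is either torsion or torsion-free, we get
\[
\theta_i=r_\sigma(a_i)-r_\sigma(b_i).
\]
The rule is therefore well defined and continuous.

To construct its inverse, fix a lift $P$ of $T$. For $\theta\in V_T$, the central charge $-\dim+i\theta$ sends the simple objects of $\Ht_P$ to the open left half-plane. It thus defines a stability condition $\sigma_\theta$ with $\Ht_P\subseteq\Sl(\frac12,\frac32)$, which depends continuously on $\theta$. The $T$-frame of $\sigma_\theta$ is $P$, and $\Im Z_T(\sigma_\theta)=\theta$. It remains to prove that
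\begin{equation}\label{eq:determined}
r_\sigma=r_{\sigma_\theta}\qquad\text{whenever }\Im Z_T(\sigma)=\theta .
\end{equation}

After applying an element of $G$, we may assume that the $T$-frame of $\sigma$ is $P$. If $\theta$ vanishes on no non-zero dimension vector, the proof of Lemma \ref{lemma:orbits} shows that $\sigma$ and $\sigma_\theta$ have the same heart. Then \eqref{eq:determined} is clear. By Lemma \ref{lemma:constant}, an arbitrary $\sigma$ with frame $P$ is a limit of stability conditions with frame $P$ that are generic in this sense. So \eqref{eq:determined} follows from Lemma \ref{lemma:continuous}.
\end{proof}

We write $p_T\in V_T$ for the coordinates of a point $p\in\X$ in the seed $T$. The next lemma shows that the coordinate changes along mutations are those of the tropical cluster variety of \cite{FG}.

\begin{lemma}\label{lemma:mutation}
Let $P$ be a lift of $T$, let $S_1,\dots,S_n$ be the simple objects of $\Ht_P$, and put $e_{jk}=\dim\Ext^1(S_j,S_k)$. Suppose that $e_{kk}=0$. If $\theta=p_T$ and $\theta'=p_{\mu_kT}$, then
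\[
\theta'_k=-\theta_k,\qquad\theta'_j=\theta_j+e_{jk}\max(\theta_k,0)+e_{kj}\min(\theta_k,0)\quad(j\neq k).
\]
\end{lemma}

\begin{proof}
The two silting mutations of $P$ at its $k$-th summand are lifts of $\mu_kT$. Their hearts are the two simple tilts of $\Ht_P$ at $S_k$, see \cite{KY,BY}. One of them has the simple object $S_k[-1]$, and simple objects of classes $[S_j]+e_{kj}[S_k]$. The other has the simple object $S_k[1]$, and simple objects of classes $[S_j]+e_{jk}[S_k]$.

If $\theta_k<0$, then $S_k$ is torsion for $\sigma_\theta$, so the heart of $\sigma_\theta$ is a tilt of the first of these hearts. If $\theta_k>0$, then $S_k$ is torsion-free, and the heart of $\sigma_\theta$ is a tilt of the second. Evaluating $\theta$ on the simple objects gives the formula. The case $\theta_k=0$ follows by continuity.
\end{proof}

\section{Transverse pairs are stability conditions}\label{sec:charts}

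In this section $(Q,W)$ is still an arbitrary Jacobi-finite QP. For $\theta\in V_T$ and a $J_T$-module $M$, put
\[
\theta^+(M)=\max_{M\twoheadrightarrow M''}\theta(M''),\qquad\theta^-(M)=\max_{M'\subseteq M}\big(-\theta(M')\big).
\]
The zero module is allowed as $M'$ and as $M''$.

\begin{defi}
A pair $(h,v)\in\X\times\X$ is \emph{transverse in $T$} if there is a $c>0$ such that
\begin{equation}\label{eq:transverse-T}
h_T^+(M)+v_T^-(M)\geq c\dim M\qquad\text{for all }M\in\md J_T .
\end{equation}
Let $\Omega_T$ be the set of these pairs. The set of \emph{transverse pairs} is $\Omega=\bigcup_T\Omega_T$.
\end{defi}

Perturbing $\theta$ changes $\theta^\pm(M)$ by at most a small multiple of $\dim M$. Hence $\Omega_T$ is open.

For a lift $P$ of $T$, let
\[
\U_P=\big\{\sigma\in\Stab(\D)\ \big|\ \Ht_P\subseteq\Sl(0,\tfrac32)\big\}.
\]
This set is open, because the condition can be checked on the finitely many simple objects of $\Ht_P$.

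\begin{thm}\label{thm:chart}
The map $\pi$ restricts to a homeomorphism $\U_P\to\Omega_T$. A stability condition in $\U_P$ has $T$-frame $P$ and central charge $Z=v_T+ih_T$.
\end{thm}

\begin{proof}
Write $\Ht=\Ht_P$. Let $\sigma\in\U_P$, and put $\A=\Sl(0,1]$ and $\A'=\Sl(-\frac12,\frac12]$. Both are tilts of $\Ht$. So $\sigma$ and $\sigma^{-1/2}$ both have frame $P$, and $Z=v_T+ih_T$. From now on we drop the subscript $T$. By Lemma \ref{lemma:orbits} and Proposition \ref{prop:coordinates}, the restriction of $\pi$ to $\U_P$ is an open embedding. We must determine its image.

Let $(\Tor,\Fr)$ and $(\Tor',\Fr')$ be the torsion pairs in $\Ht$ that define $\A$ and $\A'$. Then $h$ is non-negative on $\Fr$ and non-positive on $\Tor$. Likewise, $v$ is non-negative on $\Fr'$ and non-positive on $\Tor'$. It follows that
\begin{equation}\label{eq:values}
\begin{aligned}
h^+&=h\ \text{ on }\Fr,&\qquad h^+&=0\ \text{ on }\Tor,\\
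v^-&=0\ \text{ on }\Fr',&\qquad v^-&=-v\ \text{ on }\Tor'.
\end{aligned}
\end{equation}

\medskip\noindent\emph{Step 1: $\pi(\U_P)\subseteq\Omega_T$.}
Let $M\in\Ht$. Evaluate $h$ on the largest quotient of $M$ in $\Fr$, and $-v$ on the largest subobject of $M$ in $\Tor'$. This gives
\[
h^+(M)+v^-(M)\geq\sum_E w(\phi(E))\,|Z(E)|,\qquad w(\phi)=\max(\sin\pi\phi,0)+\max(-\cos\pi\phi,0),
\]
where $E$ runs over the HN factors of $M$. The function $w$ is positive on $(0,\frac32)$. The phases that occur lie in a compact subinterval, which is determined by the simple objects of $\Ht$. By the support property, $\dim M$ is at most a constant times $\sum_E|Z(E)|$. So \eqref{eq:transverse-T} holds.

\medskip\noindent\emph{Step 2: the constant in \eqref{eq:transverse-T} controls the support property.}
Suppose that $\sigma\in\U_P$ satisfies \eqref{eq:transverse-T} with constant $c$. Let $E$ be semistable of phase $\phi\in(0,1]$, and let $E^0,E^1$ be its $\Ht$-cohomology objects. We claim that
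\begin{equation}\label{eq:support}
c\,(\dim E^0+\dim E^1)\leq2|Z(E)| .
\end{equation}

\begin{case}
Suppose that $\phi>\frac12$. Then $E\in\A\cap\A'[1]$, so $E=E^0$ lies in $\Fr\cap\Tor'$. By \eqref{eq:values}, we have $c\dim E\leq h(E)-v(E)\leq2|Z(E)|$.
\end{case}

\begin{case}
Suppose that $\phi\leq\frac12$. Then $E\in\A\cap\A'$, so $E^0\in\Fr\cap\Fr'$ and $E^1\in\Tor\cap\Tor'$. By \eqref{eq:values},
\begin{equation}\label{eq:two-bounds}
c\dim E^0\leq h(E^0),\qquad c\dim E^1\leq-v(E^1).
\end{equation}
Since $h(E^1)\leq0\leq v(E^0)$, we also have $h(E^0)\leq h(E)$ and $-v(E^1)\leq v(E)$. Adding the two inequalities gives \eqref{eq:support}.
\end{case}

So $\sigma$ satisfies the support property with constant $c/2$, for the $\ell^1$-norm in the basis of simple objects of $\Ht$.

\medskip\noindent\emph{Step 3: it also controls the phases of $\Ht$.}
Suppose in addition that $|Z(M)|\leq R\dim M$ for all $M\in\Ht$. We claim that $\Ht\subseteq\Sl[\varepsilon,\frac32-\varepsilon]$, where $\varepsilon>0$ depends only on $c/R$.

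Let $E$ be the last HN factor of an object $M\in\Ht$, and suppose that its phase $\phi$ is at most $\frac12$. Since $\Hom(M,E^0)=\Hom(M,E)\neq0$, we have $E^0\neq0$. The object $E^0$ is a subobject of $E$ in $\A$, so its phase is at most $\phi$. By \eqref{eq:two-bounds}, $\sin\pi\phi\geq c/R$.

Now let $E[1]$ be the first HN factor of $M$, and suppose that its phase is $1+\phi$ with $0<\phi<\frac12$. Since $\Hom(E^1,M)=\Hom(E[1],M)\neq0$, we have $E^1\neq0$. The object $E^1[-1]$ is a quotient of $E$ in $\A$, so its phase is at least $\phi$. By \eqref{eq:two-bounds}, $\cos\pi\phi\geq c/R$. This proves the claim.

\medskip\noindent\emph{Step 4: $\Omega_T\subseteq\pi(\U_P)$.}
Let $(h,v)$ satisfy \eqref{eq:transverse-T} with constant $c$. For $s\geq0$, put
\[
Z_s=(v-s\dim)+i(h+s\dim).
\]
Every $Z_s$ satisfies \eqref{eq:transverse-T} with the same constant $c$. For some large $s_0$, the map $Z_{s_0}$ sends the simple objects of $\Ht$ to the open second quadrant. It is therefore the central charge of a point of $\U_P$.

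Steps 2 and 3 provide bounds that are uniform for $s\in[0,s_0]$. By Theorem \ref{thm:deformation}, there is an $\eta>0$ with the following property: if $Z_s$ comes from a point of $\U_P$, then so does $Z_{s'}$ for all $s'\in[0,s_0]$ with $|s-s'|<\eta$. Hence $Z_0$ comes from a point of $\U_P$.
\end{proof}

Up to symmetry, a single set $\U_P$ already accounts for every stability condition.

\begin{coro}\label{coro:all}
For any basic silting object $P$, the translates of $\U_P$ under $G$ and $\widetilde{\mathrm{GL}}{}^+_2(\R)$ cover $\Stab(\D)$.
\end{coro}

\begin{proof}
Given $\sigma$, apply an element of $G$ so that the $LP$-frame of $\sigma$ is $P$. By Lemma \ref{lemma:constant}, we have $\Ht_P\subseteq\Sl(\phi,\phi+2]$ for all $\phi\in(0,\delta)$, and we may take $\delta<1$. In particular, $\Ht_P\subseteq\Sl(\frac\delta2,2+\frac\delta4]$. Now act by an element of $\widetilde{\mathrm{GL}}{}^+_2(\R)$ that moves the phases $\frac\delta2$ and $1+\frac\delta4$ to $\frac18$ and $\frac38$.
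\end{proof}

\section{The Gardiner--Masur theorem: Statement and proof}\label{sec:GM}

\subsection{Statement}

Call a point $p\in\X$ \emph{positive} if there is a seed in which all its coordinates are positive.

The $g$-vector fan of $J$ is made of the cones spanned by the classes of the indecomposable summands of 2-term silting objects. Up to a shift, these are the silting objects $P'$ for which $\Ht_{P'}$ is a tilt of $\Ht_\Gamma$, see \cite{BY}. Suppose that $\theta\in V_{L\Gamma}$ lies in the interior of the cone of such a $P'$. Then $\theta$ is positive on the non-zero objects of $\Ht_{P'}$. So $\Ht_{P'}$ is the heart of $\sigma_\theta$, and the corresponding point of $\X$ is positive in the seed $LP'$. Therefore, \emph{if the $g$-vector fan of $J$ is dense, the positive points are dense in $\X$}.

\begin{thm}\label{thm:GM}
Let $(Q,W)$ be a Jacobi-finite QP whose Jacobian algebra has a dense $g$-vector fan. Then $\pi:\Stab(\D)\to\X\times\X$ has image $\Omega$, and it is a covering map onto $\Omega$ whose fibres are the $G$-orbits. In particular, it induces a homeomorphism
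\[
\Stab(\D)/G\cong\Omega .
\]
More precisely, for every seed $T$, the set $\pi^{-1}(\Omega_T)$ is the disjoint union of the sets $\U_P$, where $P$ runs over the isomorphism classes of lifts of $T$.
\end{thm}

\subsection{Proof}

The theorem rests on the following three lemmas, in which we keep its hypothesis.

\begin{lemma}\label{lemma:cover}
Every $\sigma\in\Stab(\D)$ lies in $\U_P$ for some basic silting object $P$.
\end{lemma}

\begin{proof}
Fix a seed $T$. By Lemma \ref{lemma:constant} applied to $\sigma^{1/4}$, there is a $\psi\in(\frac14,\frac38)$ such that the $T$-frame of $\sigma'^{\psi}$ is constant for $\sigma'$ near $\sigma$. In this frame, $h(\sigma'^\psi)_T=\Im(e^{-i\pi\psi}Z')$. So $\sigma'\mapsto h(\sigma'^\psi)$ is an open map near $\sigma$.

We can therefore choose $\sigma'$, with slicing at distance less than $\frac18$ from that of $\sigma$, such that $h(\sigma'^\psi)$ is positive in some seed $T'$. Let $P$ be the $T'$-frame of $\sigma'^\psi$. The torsion class defining the heart of $\sigma'^\psi$ is zero, because $h(\sigma'^\psi)_{T'}$ is non-positive on it. Thus
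\[
\Ht_P=\Sl'(\psi,\psi+1]\subseteq\Sl(0,\tfrac32).\qedhere
\]
\end{proof}

\begin{lemma}\label{lemma:positive}
If $\pi(\sigma)=\pi(\sigma')$ and $h(\sigma)$ is positive, then $\sigma$ and $\sigma'$ lie in the same $G$-orbit.
\end{lemma}

\begin{proof}
Let $T$ be a seed in which $h(\sigma)$ is positive, and let $P$ be the $T$-frame of $\sigma$. As in the previous proof, the heart of $\sigma$ is $\Ht_P$. So $\sigma\in\U_P$, and Theorem \ref{thm:chart} gives
\[
Z_T(\sigma)=v(\sigma)_T+i\,h(\sigma)_T .
\]
The same holds for $\sigma'$. Now apply Lemma \ref{lemma:orbits}.
\end{proof}

\begin{lemma}\label{lemma:closed}
Let $\sigma_k\to\sigma$ and $\sigma'_k\to\sigma'$ in $\Stab(\D)$. If $\sigma_k$ and $\sigma'_k$ lie in the same $G$-orbit for every $k$, then so do $\sigma$ and $\sigma'$.
\end{lemma}

\begin{proof}
Rotations commute with the action of $G$. By Lemma \ref{lemma:constant}, after a common small rotation we may assume that the $T$-frames are constant near $\sigma$ and near $\sigma'$. Then $Z_T$ is continuous at both points, and the claim follows from Lemma \ref{lemma:orbits}.
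\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GM}]
By Lemma \ref{lemma:cover} and Theorem \ref{thm:chart}, the map $\pi$ is a local homeomorphism with image $\Omega$.

Suppose that $\pi(\sigma)=\pi(\sigma')$. Choose pairs $(h_k,v_k)$ converging to $\pi(\sigma)$, with every $h_k$ positive. For large $k$, they have preimages $\sigma_k\to\sigma$ and $\sigma'_k\to\sigma'$. By Lemmas \ref{lemma:positive} and \ref{lemma:closed}, $\sigma$ and $\sigma'$ lie in the same $G$-orbit. So the fibres of $\pi$ are the $G$-orbits.

Let $P_0$ be a lift of $T$. By Theorem \ref{thm:chart} and the previous paragraph, every point of $\pi^{-1}(\Omega_T)$ lies in $\Phi\U_{P_0}=\U_{\Phi P_0}$ for some $\Phi\in G$. The object $\Phi P_0$ is again a lift of $T$. The sets $\U_P$ attached to non-isomorphic lifts are disjoint, because $P$ is the $T$-frame of every point of $\U_P$. Each of them is mapped homeomorphically onto $\Omega_T$. This finishes the proof.
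\end{proof}

\subsection{Surfaces and tame algebras}

\begin{coro}\label{coro:surfaces}
The conclusion of Theorem \ref{thm:GM} holds in each of the following situations.
\begin{enumerate}
\item $Q$ is the quiver of a tagged triangulation of a marked surface, with or without boundary, and $W$ is non-degenerate and Jacobi-finite.
\item The Jacobian algebra $J$ is finite-dimensional and tame.
\end{enumerate}
\end{coro}

\begin{proof}
The $g$-vector fan is dense by Yurikusa \cite{Y} in the first situation, and by Plamondon--Yurikusa \cite{PY} in the second.
\end{proof}

The potentials $S(\tau,\mathbf x)$ of \cite{L4} satisfy (1) on every surface other than a sphere with at most four punctures. This is the content of \cite[Sections 9 and 11]{L4}, together with \cite{GLS} for the five-punctured sphere.

\begin{ex}
Let $Q$ have one vertex and no arrows. There are two seeds, and their coordinates on $\X=\R$ differ by a sign. A pair is transverse in the first seed if $h>0$ or $v<0$, and in the second if $h<0$ or $v>0$. So $\Omega=\R^2\setminus\{0\}$, and $\pi$ is its universal covering by $\Stab(\D)\cong\C$.
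\end{ex}

\begin{remark}
Multiplying $\Im Z$ and $\Re Z$ by positive numbers changes neither $\Sl(0,1]$ nor $\Sl(-\frac12,\frac12]$. So the Teichm\"uller flow on $\Stab(\D)/G$ becomes $(h,v)\mapsto(e^{-t}h,e^tv)$ on $\Omega$, as it does for quadratic differentials.
\end{remark}

\section{Failure in the presence of triple arrows}\label{sec:wild}

\begin{thm}\label{thm:wild}
Suppose that, for some basic silting object $P$, the heart $\Ht=\Ht_P$ has simple objects $S_1,S_2$ without self-extensions such that
\[
\dim\Ext^1(S_1,S_2)=m\geq3,\qquad\Ext^1(S_2,S_1)=0 .
\]
Then there are two stability conditions in different $G$-orbits with the same image under $\pi$.
\end{thm}

\begin{proof}
Let $T=LP$, and let $S_3,\dots,S_n$ be the other simple objects of $\Ht$. For a large real number $R$, put
\[
Z_1(S_1)=-1-i,\qquad Z_1(S_2)=1+2i,\qquad Z_1(S_j)=R(1+2i)\quad(j\geq3).
\]
These numbers have phases in $(\frac14,\frac54]$, so they define a stability condition $\sigma_1\in\U_P$. Let $(h,v)=\pi(\sigma_1)$, and write $\theta=\Im Z_1$.

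Let $\mathcal K\subseteq\Ht$ be the Serre subcategory generated by $S_1$ and $S_2$. Let $\Ht'$ be the tilt of $\Ht$ at the torsion class $\mathcal K$. It is obtained by a simple tilt at $S_2$ followed by a simple tilt at $S_1$. So it is the heart of a lift of $T'=\mu_1\mu_2T$, and its simple objects are $S_1[-1]$, $S_2[-1]$ and certain objects $S'_j$ with $[S'_j]\in[S_j]+\mathbb Z[S_1]+\mathbb Z[S_2]$.

Applying Lemma \ref{lemma:mutation} twice to $v_T=(-1,1,R,\dots,R)$, we get
\[
v_{T'}=\big(1-m,\ m^2-m-1,\ R+O(1),\ \dots,\ R+O(1)\big).
\]
Here and below, $O(1)$ stands for a quantity independent of $R$. Regard $v_{T'}$ as a linear form on $K_0(\D)$ by means of $\Ht'$, and put $Z_2=v_{T'}+i\theta$. Then
\begin{gather*}
Z_2(S_1[-1])=(1-m)+i,\qquad Z_2(S_2[-1])=(m^2-m-1)-2i,\\
Z_2(S'_j)=R(1+2i)+O(1).
\end{gather*}
Since $m\geq3$, we have $2(m-1)<m^2-m-1$. So all these numbers have phases in an interval $(\psi,\psi+1)$ with $-\frac12<\psi<0$. Let $\sigma_2=(Z_2,\Sl_2)$ be the stability condition with $\Sl_2(\psi,\psi+1]=\Ht'$.

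The heart $\Sl_2(-\frac12,\frac12]$ is a tilt of $\Ht'$. Hence $v(\sigma_2)_{T'}=\Re Z_2=v_{T'}$, that is, $v(\sigma_2)=v$.

The heart $\Sl_2(0,1]$ is obtained from $\Ht'$ by applying $[1]$ to the torsion-free class $\Fr'=\Ht'\cap\Sl_2(\psi,0]$. The form $\theta$ is non-positive on $\Fr'$. Suppose that an object of $\Ht'$ has a composition factor $S'_j$ with $j\geq3$. Then it has a non-zero subobject that is a quotient of the projective cover of $S'_j$. This subobject has length bounded independently of $R$, so its $\theta$-value is at least $2R-O(1)>0$. It follows that $\Fr'\subseteq\mathcal K[-1]$.

Applying $[1]$ to all of $\mathcal K[-1]$ turns $\Ht'$ into $\Ht$. So $\Sl_2(0,1]$ lies between $\Ht'$ and $\Ht$, and is a tilt of $\Ht$. Therefore the $T$-frame of $\sigma_2$ is $P$, and $h(\sigma_2)_T=\theta=h_T$.

We have shown that $\pi(\sigma_1)=\pi(\sigma_2)$, and that $\sigma_1$ and $\sigma_2$ both have $T$-frame $P$. But $\Re Z_1(S_1)=-1$, whereas $\Re Z_2(S_1)=m-1$. By Lemma \ref{lemma:orbits}, they lie in different $G$-orbits.
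\end{proof}

\begin{coro}\label{coro:dichotomy}
Let $W$ be a Jacobi-finite non-degenerate potential on a connected quiver $Q$ that is not mutation equivalent to $X_6$ or $X_7$. The fibres of $\pi$ are the $G$-orbits if and only if no quiver mutation equivalent to $Q$ has three parallel arrows. In particular, this property fails whenever $Q$ is mutation-infinite.
\end{coro}

\begin{proof}
If three parallel arrows occur, Theorem \ref{thm:wild} applies, since QP-mutations are realized by silting mutations \cite{KY}. Otherwise $Q$ is mutation-finite. By \cite{FeST}, it then comes from a surface, or has type $E_\ell$, $\widetilde E_\ell$ or $E_\ell^{(1,1)}$ with $\ell\in\{6,7,8\}$. In the types $E$ the Jacobian algebra is tame by \cite[Theorem 1.2]{GLS}. So Corollary \ref{coro:surfaces} applies.
\end{proof}

\section{The once-punctured torus has infinitely many components}\label{sec:torus}

The space $\Omega$ is always connected. Indeed, the paths used in Step 4 of the proof of Theorem \ref{thm:chart} join every point of $\Omega_T$ to a convex subset of $\Omega_T$. Moreover, $\Omega_T\cap\Omega_{T'}$ contains every pair for which $h_T$ has positive and $v_{T'}$ has negative coordinates. We now show that the covering of Theorem \ref{thm:GM} can nevertheless be disconnected.

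The quiver of a triangulation of the once-punctured torus has arrows
\[
a_1,a_2:1\to2,\qquad b_1,b_2:2\to3,\qquad c_1,c_2:3\to1 .
\]
We compose paths from left to right. The potential of \cite{L4} is then
\[
W=a_1b_1c_1+a_2b_2c_2+x\,a_1b_2c_1a_2b_1c_2,\qquad x\neq0 .
\]
Exchanging the subscripts $1$ and $2$ of all arrows preserves $W$ up to cyclic equivalence. Let $g$ be the resulting autoequivalence of $\D$.

Let $S$ be the module of dimension vector $(1,1,1)$ on which $a_1$ and $b_2$ act by $1$ and all other arrows act by $0$. On $gS$, the arrows acting by $1$ are $a_2$ and $b_1$.

\begin{lemma}\label{lemma:spherical}
The objects $S$ and $gS$ are spherical, and $\Hom(S,gS[j])=0=\Hom(gS,S[j])$ for all $j$.
\end{lemma}

\begin{proof}
Both modules are uniserial, with composition factors $1,2,3$ from top to socle, and they are not isomorphic. So $\End(S)=\C$ and $\Hom(S,gS)=0$. In view of \eqref{eq:CY} and the symmetry $g$, it suffices to prove that $\Ext^1(S,S)=0=\Ext^1(S,gS)$.

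An extension of $S$ by $S$ or by $gS$ is given by off-diagonal entries $\alpha_i,\beta_i,\gamma_i\in\C$ for the arrows $a_i,b_i,c_i$. They must satisfy the relations of $J$, among which are
\begin{align*}
\partial_{c_1}W&=a_1b_1+x\,a_2b_1c_2a_1b_2,&\partial_{c_2}W&=a_2b_2+x\,a_1b_2c_1a_2b_1,\\
\partial_{a_2}W&=b_2c_2+x\,b_1c_2a_1b_2c_1,&\partial_{b_1}W&=c_1a_1+x\,c_2a_1b_2c_1a_2 .
\end{align*}
For an extension of $S$ by $S$, these four relations give $\beta_1=\alpha_2=\gamma_2=\gamma_1=0$. So the cocycles form a space of dimension at most $2$. The coboundaries form a space of dimension $3-\dim\End(S)=2$.

For an extension with submodule $gS$ and quotient $S$, the first three relations give
\[
\alpha_1+\beta_1=0,\qquad x\gamma_1=0,\qquad\gamma_2=0 .
\]
So the cocycles form a space of dimension at most $3$. The coboundaries form a space of dimension $3-\dim\Hom(S,gS)=3$. Both Ext groups therefore vanish.
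\end{proof}

\begin{thm}\label{thm:torus}
For the once-punctured torus with the potential of \cite{L4}, the space $\Stab(\D)$ has infinitely many connected components.
\end{thm}

\begin{proof}
Let $\Ht=\md J$, let $\sigma$ be a stability condition with heart $\Ht$, and let $\Stab_\triangle(\D)$ be its component. The functor $g$ preserves $\Ht$ and acts trivially on $K_0(\D)$, so $g\sigma=\sigma$. The fixed locus of $g$ is closed. It is also open, because $g$ preserves central charges and these are local coordinates. Hence $g$ fixes every point of $\Stab_\triangle(\D)$.

Let $\mathrm{Tw}_S$ and $\mathrm{Tw}_{gS}$ be the spherical twists \cite{ST}. We have $g\,\mathrm{Tw}_S\,g^{-1}\cong\mathrm{Tw}_{gS}$. By Lemma \ref{lemma:spherical},
\[
\mathrm{Tw}_S(S)\cong S[-2],\qquad\mathrm{Tw}_{gS}(S)\cong S .
\]
Let $k\neq0$. The heart $\mathrm{Tw}_S^k\Ht$ contains $S[-2k]$. Its image under $g$ is $\mathrm{Tw}_{gS}^k\Ht$, which contains $S$. No heart contains both $S$ and $S[-2k]$, so $g$ does not fix $\mathrm{Tw}_S^k\sigma$. Hence $\mathrm{Tw}_S^k\sigma\notin\Stab_\triangle(\D)$.

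It follows that the components $\mathrm{Tw}_S^k\Stab_\triangle(\D)$, for $k\in\mathbb Z$, are pairwise distinct.
\end{proof}

\end{document}
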